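\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\step}[1]{\medskip\textit{#1}.}

\title{Absence of replica symmetry breaking\\ for directed polymers in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
At low temperature, a directed polymer on a tree breaks replica symmetry and its
log-partition function has bounded fluctuations. We prove that neither happens on
$\Z^d$. For a Gaussian environment, in every dimension and throughout the low
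temperature phase, the overlap of two polymers concentrates and the fluctuations
of the log-partition function diverge. We also prove that the endpoint is
geometrically localized with full density, which was left open by Bates and
Chatterjee [\textit{Ann. Probab.} \textbf{48} (2020) 817--871]. The argument
combines the Aizenman--Sims--Starr scheme, identities of Ghirlanda--Guerra type
and a small perturbation of the Hamiltonian, following the strategy of Panchenko's
proof of the Parisi formula [\textit{Ann. Probab.} \textbf{42} (2014) 946--958].
\end{abstract}

\noindent\textit{AMS subject classifications.} 60K35, 60K37, 82B44.\\
\textit{Key words.} Directed polymers, free energy fluctuations, overlap, localization.

\section{Introduction and main results}

Derrida and Spohn \cite{DS} found that a directed polymer on a tree behaves at low
temperature like a spin glass with one step of replica symmetry breaking. Its Gibbs
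measure splits into almost disjoint families of paths with Poisson--Dirichlet
weights, and its log-partition function has fluctuations of order one; see
\cite{BRV}. Whether the polymer on $\Z^d$ does the same for large $d$ is an old
question, closely tied to the existence of an upper critical dimension for the
Kardar--Parisi--Zhang equation \cite{FH,LK}. The known localization theorems allow
both answers. The endpoint distribution has macroscopic atoms \cite{CH,CSY}. Bates
and Chatterjee \cite{BC1} proved that it is asymptotically purely atomic, and that it
sits in one bounded region for a positive fraction of times. They obtained a
fraction close to one only under an unproved ``single copy condition.'' Such a
favorite region is known to exist in some solvable models with $d=1$ \cite{CN,DZ}.
The path localization theorems of \cite{BC2,Bates} allow several distinct favorite
paths. Divergence of the fluctuations is known for $d=1$ \cite{Piza,BC3}, but we are
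not aware of a proof at a fixed temperature for any $d\geq2$. In this paper we rule
out the behavior of the tree in every dimension.

Let $d\geq1$, and let $\omega(t,y)$, for $t\geq1$ and $y\in\Z^d$, be independent
standard Gaussian random variables. For a nearest-neighbor path
$\gamma=(\gamma_0,\ldots,\gamma_N)$ with $\gamma_0=0$, the Hamiltonian is
\begin{equation}
H_N(\gamma)=\sum_{1\leq t\leq N}\omega(t,\gamma_t).
\end{equation}
Given $\beta>0$, the partition function and the Gibbs measure are
\begin{equation}
Z_N=(2d)^{-N}\sum_\gamma e^{\beta H_N(\gamma)},\qquad
G_N(\gamma)=\frac{(2d)^{-N}e^{\beta H_N(\gamma)}}{Z_N}.
\end{equation}
We write $\la\cdot\ra$ for the average over independent replicas
$\gamma^1,\gamma^2$ drawn from $G_N$, and
\begin{equation}
R_{1,2}=\frac1N\sum_{1\leq t\leq N}I(\gamma^1_t=\gamma^2_t)
\end{equation}
for their overlap. The following facts can be found in \cite{Comets}. The free
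energy $f(\beta)=\lim N^{-1}\log Z_N$ exists almost surely and in $L^1$, and is
nonrandom and convex. There is $\beta_c=\beta_c(d)<\infty$ such that
\begin{equation}\label{low}
f(\beta)<\beta^2/2\quad\mbox{if and only if}\quad\beta>\beta_c.
\end{equation}
This is the low temperature phase. One has $\beta_c=0$ for $d=1,2$ and $\beta_c>0$
for $d\geq3$. For $\beta<\beta_c$, the sequence $\log Z_N-N\beta^2/2$ converges
almost surely, so its fluctuations are bounded.

\begin{theorem}[Replica symmetry and divergence of fluctuations]\label{Th1}
Let $d\geq1$ and $\beta>\beta_c$. Then
\begin{equation}\label{RS}
\lim_{N\to\infty}\E\bigl\la(R_{1,2}-\la R_{1,2}\ra)^2\bigr\ra=0
\end{equation}
and
\begin{equation}\label{fluct}
\lim_{N\to\infty}\ \sup_{x\in\mathbb R}\ \Prob(x\leq\log Z_N\leq x+1)=0.
\end{equation}
In particular, $\operatorname{Var}(\log Z_N)\to\infty$. Moreover,
$f'(\beta+)<\beta$, and if $f$ is differentiable at $\beta$, then
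$R_{1,2}\to1-f'(\beta)/\beta$ in probability under $\E\la\cdot\ra$.
\end{theorem}

Let $x_N$ be the most likely value of $\gamma_N$ under $G_N$, with ties broken
lexicographically.

\begin{theorem}[The favorite region]\label{Th2}
Let $d\geq1$ and $\beta>\beta_c$. For every $\eps>0$ there is a constant $K$ such
that, almost surely,
\begin{equation}
\limsup_{T\to\infty}\frac1T\sum_{N\leq T}G_N\bigl(|\gamma_N-x_N|_1>K\bigr)\leq\eps.
\end{equation}
\end{theorem}

Theorem \ref{Th2} gives geometric localization with full density in the sense of
\cite{BC1}. Both theorems are qualitative, and we obtain no lower bound on the
fluctuation exponent. The proof uses that the environment is Gaussian and that the
temperature is positive.

\section{Proof}

The plan is taken from Panchenko \cite{Pan}. One studies the Gibbs measure through
the increments of the free energy, as in the Aizenman--Sims--Starr scheme
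\cite{ASS}. One then passes to an asymptotic Gibbs measure and identifies it by the
Ghirlanda--Guerra identities \cite{GG}, with the help of a small perturbation. In
\cite{Pan} the limit is a Ruelle cascade, whose weights decay polynomially. Here
the increments force the weights to decay faster than any power, and the identities
then leave room for only one state. The ultrametricity theorem is therefore not
needed. Chatterjee \cite{Chat} used the Ghirlanda--Guerra identities to exclude
replica symmetry breaking in the random field Ising model, where the other input
was the FKG inequality. The link between stability and the tail of the weights is
also central in \cite{RA}. The finite dimension of the lattice enters decisively in
Proposition \ref{PropCheap}, whose proof is a counting argument in the style of
Kesten \cite{Kesten}.

From now on $\beta>\beta_c$ is fixed and $f=f(\beta)$. We denote by $L$ a constant
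that depends only on $\beta$ and $d$ and may change from line to line. The Euclidean
norm is $|\cdot|$ and the Hilbert--Schmidt norm is $\|\cdot\|$. For $s\leq t$, let
\[
Z_{s,t}(x,y)=(2d)^{s-t}\sum_{\gamma:\,\gamma_s=x,\,\gamma_t=y}
\exp\Bigl(\beta\sum_{s<r\leq t}\omega(r,\gamma_r)\Bigr),
\]
where the sum is over nearest-neighbor paths on $[s,t]$, and let
$Z_N(y)=Z_{0,N}(0,y)$. For even $m$, put
\[
\zeta_m(y)=Z_{0,m}(y,y),\qquad\zeta_m=\zeta_m(0),\qquad
D_m=\E(mf-\log\zeta_m)_+ .
\]
The variables $\zeta_m(y)$ at sites with mutual $\ell^\infty$-distances greater than
$m$ are independent.

We need two standard estimates. For $0<b\leq1$, cutting the paths at multiples of
$N$ gives $\E Z_{kN}^b\leq(\sum_y\E Z_N(y)^b)^k$. Using Jensen's inequality and
letting $k\to\infty$, we get
\begin{equation}\label{frac}
e^{bNf}\leq\sum_y\E Z_N(y)^b .
\end{equation}
There are at most $(2N+1)^d$ nonzero terms. By Gaussian concentration, each is at
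most $\exp(b\,\E\log Z_N(y)+b^2\beta^2N/2)$. Taking $b=N^{-1/2}$, we find $y$ with
$\E\log Z_N(y)\geq Nf-LN^{2/3}$. For every $y$,
\begin{equation}\label{loop}
\zeta_{2N}\geq Z_N(y)Z_{N,2N}(y,0),
\end{equation}
and the two factors are independent and have the same law. Since
$\operatorname{Var}(\log\zeta_m)\leq\beta^2m$, this gives
\begin{equation}\label{Dm}
D_m\leq Lm^{2/3}.
\end{equation}

\step{The Aizenman--Sims--Starr scheme}
We will need general boundary conditions. A \emph{system} is a triple $(n,u,w)$,
where $n\geq0$ is an integer and $(u,w)$ is a pair of random functions on $\Z^d$,
independent of $\omega$. We require that $u\geq0$ has finite nonempty support, that
$w>0$, and that
\[
B(n')=\E\log\sum_{x,y}u(x)Z_{0,n'}(x,y)w(y)
\]
is finite for all $n'\geq0$. The Gibbs measure of the system gives a path
$(\gamma_0,\ldots,\gamma_n)$ a weight proportional to
$u(\gamma_0)e^{\beta H_n(\gamma)}w(\gamma_n)$. Under this measure the path is a
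Markov chain. We keep the notation $\la\cdot\ra$ and $R_{1,2}$, and denote the law
of $\gamma_s$ by $\pi_s$. The original polymer is the system $(N,\delta_0,1)$. For
even $m$, let
\begin{equation}
\Delta_m=B(n+m)-B(n)-mf .
\end{equation}
The cavity will be a slab of $m$ time steps, which can be inserted at any time $s$.

\begin{lemma}\label{LemASS}
Let $0\leq s\leq n$, let $m$ be even and let $x\geq0$. Take the field
$\zeta_m(\cdot)$ independent of $\pi_s$. Suppose that $\Omega$ is an event
determined by $\pi_s$ on which
\[
\Prob\Bigl(\sum_y\pi_s(y)\zeta_m(y)\geq e^{mf+x}\Bigm|\pi_s\Bigr)\geq\frac12 .
\]
Then $x\,\Prob(\Omega)\leq2(\Delta_m+D_m)$. In particular, $\Delta_m+D_m\geq0$.
\end{lemma}

\begin{proof}
In the system of length $n+m$, keep only the paths with $\gamma_s=\gamma_{s+m}$.
Deleting the times in $(s,s+m]$ leaves a copy of the system of length $n$,
independent of the deleted slab. Hence $\Delta_m\geq\E X$ for
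$X=\log\sum_y\pi_s(y)\zeta_m(y)-mf$. By assumption,
$\E X_+\geq x\,\Prob(\Omega)/2$. By Jensen's inequality,
$X\geq\sum_y\pi_s(y)(\log\zeta_m(y)-mf)$, so $\E X_-\leq D_m$.
\end{proof}

Let $c_0=(\beta^2/2-f)/2$, which is positive by (\ref{low}).

\begin{lemma}\label{LemDust}
Given $\eps>0$, for every large enough even $m$ there is $r$ such that, for every
system and every $s$,
\[
\Prob(\mbox{the $r$ largest atoms of $\pi_s$ have total mass less than $1-\eps$})
\leq\frac{2(\Delta_m+D_m)}{c_0m}.
\]
\end{lemma}

\begin{proof}
On this event, removing the $r$ largest atoms leaves a measure $\nu$ of mass at
least $\eps$ whose atoms are at most $1/r$. Given $\pi_s$, the sum
$\sum_y\nu(y)\zeta_m(y)$ has mean at least $\eps\E\zeta_m$ and variance at most
$(2m+1)^d\E\zeta_m^2/r$. For large $r$, it exceeds $\eps\E\zeta_m/2$ with
probability at least $1/2$. Since $\E\zeta_m\geq(2m+1)^{-d}e^{m\beta^2/2}$,
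Lemma \ref{LemASS} applies with $x=c_0m$ when $m$ is large.
\end{proof}

With $\eps=1/2$ and the corresponding $r$, this implies
\begin{equation}\label{atoms}
\Prob\Bigl(|\pi_s|^2<\frac1{4r}\Bigr)\leq\frac{2(\Delta_m+D_m)}{c_0m}.
\end{equation}
Let us apply this to the original polymer. Fix a large even $m$ with
$4(1+D_m)<c_0m$. Since $N^{-1}\E\log Z_N\to f$, we have $\Delta_m\leq1$ for
infinitely many $N$. For these $N$,
$\E\la R_{1,2}\ra=N^{-1}\sum_{1\leq s\leq N}\E|\pi_s|^2\geq1/(8r)$. By continuity,
$m$ and $r$ can be chosen to work for all $\beta'$ near $\beta$. Gaussian
integration by parts gives
$\partial_\beta\E\log Z_N=\beta N(1-\E\la R_{1,2}\ra)$, so, by convexity,
$f'(\beta'-)\leq\beta'(1-1/(8r))$. Letting $\beta'\downarrow\beta$ and using
convexity again, we obtain
\begin{equation}\label{q}
q:=1-\frac{f'(\beta+)}{\beta}>0,\qquad
\liminf_{N\to\infty}\E\la R_{1,2}\ra\geq q .
\end{equation}

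\step{The cost of upper deviations}
The next result says that the ratio of the cost of an upper deviation to its size
can be made arbitrarily small. This is false for the polymer on a tree.

\begin{proposition}\label{PropCheap}
For every $b>0$ there is $c>0$ such that, for all large even $m$,
\[
\Prob(\log\zeta_m\geq mf+cm)\geq e^{-bcm}.
\]
\end{proposition}

\begin{proof}
Let
\[
\lambda=\inf\Bigl\{-\frac1x\log\Prob(\log\zeta_m\geq mf+x):
m\geq2\mbox{ even},\ x>0\Bigr\}\in[0,\infty).
\]
It is enough to show that $\lambda=0$. Indeed, we can then choose $m_0,x_0$ with
$\Prob(\log\zeta_{m_0}\geq m_0f+x_0)\geq e^{-bx_0/3}$. Write $m=jm_0+m_1$ with
$0\leq m_1<m_0$. Then $\zeta_m$ is at least a product of $j$ independent copies of
$\zeta_{m_0}$ and an independent copy of $\zeta_{m_1}$. Requiring the above
deviation of the first $j$ factors, and that the last one be at least its median,
gives the claim with $c=x_0/(2m_0)$.

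Suppose that $\lambda>0$. In the rest of this proof, $L$ may depend on $\lambda$.
By (\ref{loop}), $\Prob(\log Z_N(y)\geq Nf+x)^2\leq e^{-2\lambda x}$. Therefore, for
$N\geq2$ and all $x$,
\begin{equation}\label{tail}
\Prob(\log Z_N\geq Nf+x)\leq N^Le^{-\lambda x}.
\end{equation}
If $F$ is a convex Lipschitz function of a standard Gaussian vector, then
$a\mapsto a^{-1}\log\E e^{aF}$, extended by $\E F$ at zero, is convex on
$[0,\infty)$; see Chen \cite[Theorem 1]{Chen}. (The Bou\'e--Dupuis formula \cite{BD}
writes it as a supremum, over adapted $v$, of the convex functions
$\E[F(W_1+a\int_0^1v)-\frac a2\int_0^1|v|^2]$, where $W$ is a Brownian motion.)
Call this function $\varphi$ for $F=\log Z_N$, and take $a=\min(\lambda,1)/3$. By
(\ref{frac}), $\varphi(a)\geq Nf-L\log N$, and by (\ref{tail}),
$\varphi(2a)\leq Nf+L\log N$. Thus
\[
\E\log Z_N\geq2\varphi(a)-\varphi(2a)\geq Nf-L\log N.
\]
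Together with (\ref{tail}), this gives $\E(Nf-\log Z_N)_+\leq L\log N$. By Markov's
inequality and (\ref{q}), there is a constant $L_1$ such that the event
\[
\Omega=\bigl\{\la R_{1,2}\ra\geq q/2,\ \log Z_N\geq Nf-L_1\log N\bigr\}
\]
has probability at least $q/4$ for large $N$.

Fix $k\geq1$. For $\mathbf t=(t_1,\ldots,t_k)$ with $1\leq t_1<\cdots<t_k\leq N$, let
$M_{\mathbf t}$ be the largest atom of the law of
$(\gamma_{t_1},\ldots,\gamma_{t_k})$ under $G_N$. Expanding the $k$th power of the
overlap, we see that on $\Omega$
\[
(qN/2)^k\leq N^k\la R_{1,2}^k\ra\leq k!\sum_{\mathbf t}M_{\mathbf t}+k^2N^{k-1}.
\]
So there is $c_k>0$ such that, on $\Omega$ and for large $N$, at least $c_kN^k$
tuples satisfy $M_{\mathbf t}\geq c_k$.

We will insert an upper deviation at each time of such a tuple. Choose $m_0,x_0$
for which the ratio in the definition of $\lambda$ is at most
$\lambda(1+1/(2d+4))$, and put
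\[
j=\Bigl\lceil\frac{(d+2)\log N}{\lambda x_0}\Bigr\rceil,\quad m=jm_0,\quad
x=jx_0,\quad p=\Prob(\log\zeta_m\geq mf+x).
\]
The definition of $\lambda$ bounds $p$ from above, and concatenation of $j$ loops
bounds it from below:
\begin{equation}\label{pbounds}
L^{-1}N^{-1/2}e^{-\lambda x}\leq p\leq e^{-\lambda x}\leq N^{-d-2}.
\end{equation}
In particular, $p\geq N^{-d-3}$ for large $N$.

Consider an environment of length $N'=N+km$. Given $\mathbf t$, delete the slabs
$(s_i,s_i+m]$, where $s_i=t_i+(i-1)m$ for $i\leq k$. What remains is a standard
environment of length $N$, independent of the slabs. Let $\Omega_{\mathbf t}$ be the
event that
\begin{itemize}
\item[(i)] the remaining environment is in $\Omega$ and has $M_{\mathbf t}\geq c_k$;
\item[(ii)] $\log Z_{s_i,s_i+m}(y_i,y_i)\geq mf+x$ for all $i\leq k$, where
$(y_1,\ldots,y_k)$ is the lexicographically first point attaining $M_{\mathbf t}$.
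\end{itemize}
By independence, $\sum_{\mathbf t}\Prob(\Omega_{\mathbf t})\geq(q/4)c_k(Np)^k$. On
each $\Omega_{\mathbf t}$, for large $N$,
\begin{equation}\label{boosted}
\log Z_{N'}\geq N'f+kx-(L_1+1)\log N .
\end{equation}
By (\ref{tail}), the event (\ref{boosted}) has probability at most
$N^{L_2}e^{-\lambda kx}$ for large $N$, where $L_2$ \emph{does not depend on} $k$.

It remains to bound the number of events $\Omega_{\mathbf t}$ that occur together.
Let $V$ be the number of $s\in[0,N'-m]$ such that $\log Z_{s,s+m}(y,y)\geq mf+x$ for
some $y\in[-N,N]^d$. At most $V^k$ of the events occur. If $V>Km$, then $K$ of these
times correspond to disjoint slabs, so
\[
\Prob(V>Km)\leq\bigl(N'(2N+1)^dp\bigr)^K\leq(L/N)^K .
\]
Taking $K=(d+3)k+1$, we conclude that
\[
(q/4)c_k(Np)^k\leq(Km)^kN^{L_2}e^{-\lambda kx}+(2N)^k(L/N)^K .
\]
The last term is $o((Np)^k)$, and $m=O(\log N)$. By (\ref{pbounds}), it follows that
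$N^{k/2}=O(N^{L_2}\log^kN)$. This is false for $k>2L_2$.
\end{proof}

\step{Asymptotic Gibbs weights}
Call a sequence of systems \emph{regular} if $n\to\infty$ and there is $A<\infty$
such that
\begin{equation}\label{regular}
\limsup\Delta_m\leq Am^{3/4}\qquad\mbox{for each }m=2^i,\ i\geq1.
\end{equation}
We omit the index of the sequence from the notation. Given two times $s,s'$, which
may vary along the sequence, let $\pi$ be the law of $(\gamma_s,\gamma_{s'})$. We
number the two coordinates in the decreasing order of $\pi_s$ and of $\pi_{s'}$,
respectively, and view $\pi$ as a random element of $\ell^1(\N^2)$.

\begin{lemma}\label{LemThin}
Along a regular sequence, the laws of $\pi$ are tight in $\ell^1(\N^2)$. Every limit
in distribution $\pi^*$ satisfies $\sum_\alpha\pi^*(\alpha)^a<\infty$ almost surely,
for every $a>0$.
\end{lemma}

\begin{proof}
Tightness follows from Lemma \ref{LemDust}, (\ref{Dm}) and (\ref{regular}). An entry
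of $\pi^*$ is at most the geometric mean of its row sum and its column sum. So it
suffices to prove the second claim for a limit $\pi_s^*$ of the ordered atoms of
$\pi_s$.

Let $b=a/9$, take $c$ from Proposition \ref{PropCheap}, and put $m=2^i$ and
$x_i=cm/2$. Suppose that $\pi_s$ has at least $e^{4bx_i}=e^{2bcm}$ atoms greater
than $e^{-x_i}$. For large $i$, we can select at least $e^{bcm}$ of them at mutual
$\ell^\infty$-distances greater than $m$. With probability at least $1-1/e$, one of
the selected sites has $\log\zeta_m(y)\geq mf+2x_i$. Thus Lemma \ref{LemASS} applies
with $x=x_i$. Since the condition on the atoms is open,
\[
\Prob(\pi_s^*\mbox{ has at least }e^{4bx_i}\mbox{ atoms greater than }e^{-x_i})
\leq\frac{L(A+1)}{c}\,2^{-i/4}.
\]
By the Borel--Cantelli lemma, for all large $i$ the atoms in
$(e^{-x_{i+1}},e^{-x_i}]$ contribute at most $e^{4bx_{i+1}-ax_i}=e^{-bx_i}$ to the
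sum of the $a$th powers.
\end{proof}

\step{The Ghirlanda--Guerra identities}
Consider a system and a window $W=(s,s+k]\subseteq(0,n]$. Encode the path in $W$ by
the vector $\sigma=(I(\gamma_t=y))_{t\in W,\,y\in\Z^d}$. Then $|\sigma|^2=k$, and the
energy in the window is $\omega\cdot\sigma$. The values of
$\alpha=(\gamma_s,\gamma_{s+k})$ will play the role of states, with weights
$\pi(\alpha)$. Let $\la\cdot\ra_\alpha$ be the Gibbs average conditioned on
$\alpha$. Denote by $\rho_\alpha$ and $C_\alpha$ the mean and the covariance matrix
of $\sigma$ under $\la\cdot\ra_\alpha$, and let $\rho=\la\sigma\ra$. Scalar products
among the vectors $\rho_\alpha$ and $\rho$ lie in $[0,k]$, and $\|C_\alpha\|\leq k$.
Define
\begin{equation}\label{kappa}
\kappa_\alpha=\frac1k\bigl(\omega\cdot\rho_\alpha-\beta(k-|\rho_\alpha|^2)\bigr),
\qquad\Theta_\alpha=\min\bigl((\kappa_\alpha)_+,1\bigr).
\end{equation}
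These depend only on $\alpha$ and on the environment in $W$.

Let $\nabla$ be the gradient with respect to the environment in $W$. Then
$\nabla\log\pi(\alpha)=\beta(\rho_\alpha-\rho)$ and
$\nabla\rho_\alpha=\beta C_\alpha$. Since
$\operatorname{tr}C_\alpha=k-|\rho_\alpha|^2$, Gaussian integration by parts,
conditionally on the boundary conditions, gives
\begin{equation}\label{GG}
\E\sum_\alpha\psi_\alpha\kappa_\alpha
=\frac1k\,\E\sum_\alpha\nabla\psi_\alpha\cdot\rho_\alpha
\end{equation}
for locally Lipschitz functions $\psi_\alpha$ for which both sides converge
absolutely. The choice $\psi_\alpha=\pi(\alpha)$ gives
\begin{equation}\label{GG1}
\E\la\kappa_\alpha\ra=\beta v(W),\qquad\mbox{where }
v(W)=\frac1k\,\E\bigl\la|\rho_\alpha-\rho|^2\bigr\ra .
\end{equation}
Integrating by parts twice, we also get
$\E\la(\omega\cdot\sigma)^2\ra\leq k+2\beta^2k^2$, and so
$\E\la\kappa_\alpha^2\ra\leq L$. Since
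$\kappa_\alpha\leq(1+|\kappa_\alpha|)\Theta_\alpha$,
\begin{equation}\label{vTheta}
v(W)\leq L\bigl(\E\la\Theta_\alpha\ra\bigr)^{1/2}.
\end{equation}

To see what (\ref{GG}) means, imagine that the $\rho_\alpha$ are orthogonal and of
equal length, and that $\kappa_\alpha$ is a constant $\kappa$. For
$\psi_\alpha=\pi(\alpha)^r$, $r\geq1$, it becomes the Ghirlanda--Guerra recursion for
the moments of Poisson--Dirichlet weights with parameter proportional to $\kappa$.
Such weights are compatible with Lemma \ref{LemThin} only if $\kappa=0$. The next
lemma reaches the corresponding conclusion without these assumptions, by using a
small exponent in place of $r$.

\begin{lemma}\label{LemGG}
Consider a regular sequence, and windows such that $k\to\infty$ and
$\Pi:=k^{-1}\E\la\|C_\alpha\|\ra\to0$. Then $\E\la\Theta_\alpha\ra\to0$.
\end{lemma}

\begin{proof}
Differentiating (\ref{kappa}), we get
\[
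k\,\nabla\kappa_\alpha\cdot\rho_\alpha=|\rho_\alpha|^2
+\beta\,\omega\cdot C_\alpha\rho_\alpha+2\beta^2\rho_\alpha\cdot C_\alpha\rho_\alpha .
\]
Here $\rho_\alpha\cdot C_\alpha\rho_\alpha\leq k\|C_\alpha\|$ and
$|\omega\cdot C_\alpha\rho_\alpha|^2\leq\la(\omega\cdot\sigma)^2\ra_\alpha\,
k\|C_\alpha\|$. Hence
\begin{equation}\label{slow}
\frac1k\,\E\bigl\la|\nabla\kappa_\alpha\cdot\rho_\alpha|\bigr\ra
\leq\frac1k+L\sqrt\Pi\to0 .
\end{equation}
Fix $\eps>0$. Let $\theta(x)=\min((x/\eps-1)_+,1)$ and $a=\min(1,\eps/(4\beta))$. For
$0<\delta<1$, define new weights by
\[
\hat\pi(\alpha)=\frac{\chi(\pi(\alpha))}{S},\qquad
\chi(x)=x(x+\delta)^{a-1},\qquad S=\sum_\alpha\chi(\pi(\alpha)).
\]
Then $S\geq1/2$ and $\pi(\alpha)/(2S)\leq\hat\pi(\alpha)\leq2\pi(\alpha)/\delta$. Let
\[
T=\sum_\alpha\hat\pi(\alpha)\frac{\delta}{\pi(\alpha)+\delta}\in[0,1].
\]
Since $0\leq x\chi'(x)/\chi(x)\leq a+\delta/(x+\delta)$,
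\[
\frac1k\,|\nabla\log\hat\pi(\alpha)\cdot\rho_\alpha|
\leq\beta\Bigl(2a+\frac{\delta}{\pi(\alpha)+\delta}+T\Bigr).
\]
Apply (\ref{GG}) with $\psi_\alpha=\hat\pi(\alpha)\theta(\kappa_\alpha)$, and write
$\Psi=\sum_\alpha\psi_\alpha$. Since $x\theta(x)\geq\eps\theta(x)$, we obtain
\[
\eps\,\E\Psi\leq2a\beta\,\E\Psi+2\beta\,\E T
+\frac{2}{\eps\delta k}\,\E\bigl\la|\nabla\kappa_\alpha\cdot\rho_\alpha|\bigr\ra .
\]
By (\ref{slow}) and the choice of $a$, $\E\Psi\leq(4\beta/\eps)\E T+o(1)$.

By Lemma \ref{LemThin}, we may assume that $\pi$ converges in distribution to
$\pi^*$. For fixed $\delta$, both $S$ and $T$ are continuous functions of
$\pi\in\ell^1$, and their values at $\pi^*$ satisfy
\[
S(\pi^*)\leq S^*:=\sum_\alpha\pi^*(\alpha)^a<\infty,\qquad
T(\pi^*)\leq2\sum_\alpha\pi^*(\alpha)^a\frac{\delta}{\pi^*(\alpha)+\delta}.
\]
By dominated convergence, $\E T(\pi^*)\to0$ as $\delta\to0$. Finally,
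$\la\theta(\kappa_\alpha)\ra\leq\min(1,2S\Psi)$, so for every $K$
\[
\limsup\E\la\theta(\kappa_\alpha)\ra
\leq\Prob(S^*\geq K)+\frac{8\beta K}{\eps}\,\E T(\pi^*).
\]
Letting $\delta\to0$ and then $K\to\infty$ shows that the left side is zero. Since
$\Theta_\alpha\leq2\eps+\theta(\kappa_\alpha)$, the lemma follows.
\end{proof}

\step{Identifying the asymptotic Gibbs measure}
We now use the Markov property to find windows that satisfy the hypothesis of Lemma
\ref{LemGG}. For $1\leq t\leq n$ and $\ell\geq1$, let $\pi_t^\ell$ be the conditional
Gibbs law of $\gamma_t$ given $(\gamma_r:|r-t|\geq\ell)$, and put
\[
U_t(\ell)=\E\bigl\la|\pi_t^\ell-\pi_t|^2\bigr\ra,\qquad
g(\ell)=\frac1n\sum_{1\leq t\leq n}U_t(\ell).
\]
These numbers lie in $[0,1]$. They are nonincreasing in $\ell$, because $\pi_t^\ell$
is a reverse martingale.

For $t\in W$, let $\pi_t^W$ be the conditional law of $\gamma_t$ given $\alpha$. By
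the Markov property, it is also the conditional law given the path outside
$(s,s+k)$. This conditioning is finer than the one in $\pi_t^k$. If
$s+\ell\leq t\leq s+k-\ell$, it is coarser than the one in $\pi_t^\ell$. The first
fact gives
\begin{equation}\label{vU}
v(W)\geq\frac1k\sum_{t\in W}U_t(k).
\end{equation}
Now let $s+\ell\leq t\leq s+k-\ell$, and let $t'\in W$ satisfy $|t'-t|\geq\ell$. In
the block $C_\alpha^{t,t'}$ of $C_\alpha$ that corresponds to the times $t,t'$, we can
replace the indicator vector of $\gamma_t$ by $\pi_t^\ell$. By the Cauchy--Schwarz
inequality and the orthogonality of martingale increments,
\[
\E\bigl\la\|C_\alpha^{t,t'}\|^2\bigr\ra
\leq\E\bigl\la|\pi_t^\ell-\pi_t^W|^2\bigr\ra\leq U_t(\ell)-U_t(k).
\]
There are at most $4\ell k$ other blocks, each of norm at most one. Therefore, for
$\ell\leq k$,
\begin{equation}\label{pure}
\Pi^2\leq\frac{4\ell}k+\frac1k\sum_{t\in W}\bigl(U_t(\ell)-U_t(k)\bigr).
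\end{equation}
Let $C$ be the unconditional Gibbs covariance matrix of $\sigma$ for $W=(0,n]$. The
same argument gives
\begin{equation}\label{Cg}
\frac{\E\|C\|^2}{n^2}\leq\frac{2\ell}n+g(\ell).
\end{equation}
This controls the overlap, since $nR_{1,2}=\sigma^1\cdot\sigma^2$ and hence
\begin{equation}\label{varR}
\bigl\la(R_{1,2}-\la R_{1,2}\ra)^2\bigr\ra
=\frac{\|C\|^2+2\rho\cdot C\rho}{n^2}\leq\frac{3\|C\|}{n}.
\end{equation}

\begin{proposition}\label{PropDecay}
Along every regular sequence, $\lim_{\ell\to\infty}\limsup g(\ell)=0$.
\end{proposition}

\begin{proof}
Otherwise, along a subsequence, $g(\ell)\to g^*(\ell)$ for all $\ell$, and
$g^*(\ell)$ decreases to some $g^*(\infty)>0$. Let $k\to\infty$ so slowly that
$k/n\to0$ and $g(k)\to g^*(\infty)$. Average (\ref{vU}) and (\ref{pure}) over all
windows of length $k$. The average of $v(W)$ is at least $g^*(\infty)-o(1)$. The
upper limit of the average of $\Pi^2$ is at most $g^*(\ell)-g^*(\infty)$ for every
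$\ell$, so it is zero. Since $v(W)\leq1$, we can choose windows with $\Pi\to0$ and
$v(W)\geq g^*(\infty)/2$. This contradicts Lemma \ref{LemGG} and (\ref{vTheta}).
\end{proof}

We will use this result in a form that can be averaged over systems. For a given
system, let $Q_1=\E\la\Theta_\alpha\ra$ for the window $(0,n]$. Let
$Q_2=\E\la I(|\gamma_n-x^*|_1>2n)\ra$, where $x^*$ is the lexicographically first
maximizer of $\pi_n$.

\begin{lemma}\label{LemAverage}
For every $\eps>0$ there is $M$ such that every system with $n\geq M$ satisfies
\begin{equation}\label{average}
\max(Q_1,Q_2)\leq\eps+\eps\sum_{1\leq i\leq M}2^{-3i/4}
\bigl(\Delta_{2^i}+D_{2^i}\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Otherwise, choose a counterexample for each $M$. The left side is at most one and
the terms on the right are nonnegative, so the counterexamples form a regular
sequence. It suffices to show that $Q_1$ and $Q_2$ tend to zero along it.

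By (\ref{pure}) and Proposition \ref{PropDecay}, $\Pi\to0$ for the window $(0,n]$.
Thus $Q_1\to0$ by Lemma \ref{LemGG}. Next, two paths with
$|\gamma_n^1-\gamma_n^2|_1>2n$ do not meet, so
\[
\pi_n(x^*)\,\bigl\la I(|\gamma_n-x^*|_1>2n)\bigr\ra
\leq\bigl\la I(R_{1,2}=0)\bigr\ra
\leq\frac{\la(R_{1,2}-\la R_{1,2}\ra)^2\ra}{\la R_{1,2}\ra^2}.
\]
The numerator tends to zero in mean by (\ref{Cg}), (\ref{varR}) and Proposition
\ref{PropDecay}. By (\ref{atoms}) and (\ref{regular}), $|\pi_s|^2$ is asymptotically
bounded away from zero in probability, uniformly in $s$. The same is then true of
$\la R_{1,2}\ra=n^{-1}\sum_{1\leq s\leq n}|\pi_s|^2$ and of
$\pi_n(x^*)\geq|\pi_n|^2$. Hence $Q_2\to0$.
\end{proof}

By (\ref{Dm}), $\sum_{i\geq1}2^{-3i/4}D_{2^i}\leq L$. So, if we average
(\ref{average}) over a family of systems in which each $\Delta_m$ has average at
most $o(1)$, the right side becomes at most $L\eps+o(1)$. Each of our two theorems
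comes from a choice of such a family.

\begin{proof}[Proof of Theorem \ref{Th2}]
Given $\eps$, take $M$ from Lemma \ref{LemAverage}. Let $\mathcal F_t$ be generated
by the environment up to time $t$. For $N\geq M$, condition on $\mathcal F_{N-M}$ and
consider the system $(M,u,1)$, where $u$ is the law of the endpoint under $G_{N-M}$.
For this system,
\[
Q_2=\E\bigl(G_N(|\gamma_N-x_N|_1>2M)\bigm|\mathcal F_{N-M}\bigr),\qquad
\Delta_m=\E\Bigl(\log\frac{Z_{N+m}}{Z_N}\Bigm|\mathcal F_{N-M}\Bigr)-mf .
\]
The variables inside these conditional expectations are
$\mathcal F_{N+m}$-measurable. They are bounded in $L^2$ uniformly in $N$, since
$Z_{N+m}/Z_N$ and its reciprocal have means at most $e^{m\beta^2/2}$. Subtracting the
conditional expectations gives martingale differences along each residue class of
$N$ modulo $M+m$. So, almost surely, removing the conditional expectations changes
the Ces\`aro averages by $o(1)$. Since $N^{-1}\log Z_N\to f$, the Ces\`aro average of
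$\Delta_m$ tends to zero almost surely. Averaging (\ref{average}) proves the theorem
with $K=2M$ and with $L\eps$ in place of $\eps$.
\end{proof}

\step{The perturbation}
Averaging over $N$ would prove Theorem \ref{Th1} only for most $N$. To reach all
$N$, we add a small multiple of the observables $\Theta_\alpha$ to the Hamiltonian
and use convexity.

\begin{proposition}\label{PropAll}
For the systems $(N,\delta_0,1)$, we have
$\lim_{\ell\to\infty}\limsup_{N\to\infty}g(\ell)=0$.
\end{proposition}

\begin{proof}
Fix $0<p<1/2$. Let $n_1,n_2,\ldots$ be independent of each other and of $\omega$,
with $\Prob(n_j=2i)=p(1-p)^i$ for $i\geq0$. Cut the time axis into consecutive
windows $W_j$ of lengths $n_j$. Let $\Theta_j(\gamma)$ be the quantity
$\Theta_\alpha$ in (\ref{kappa}) for the window $W_j$, with $\Theta_j=0$ if $n_j=0$.
For $N_k=n_1+\cdots+n_k$, define
\[
Y_k(\tau)=\E\log\Bigl((2d)^{-N_k}\sum_\gamma
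\exp\Bigl(\beta H_{N_k}(\gamma)+\tau\sum_{j\leq k}\Theta_j(\gamma)\Bigr)\Bigr),
\]
where the sum is over the paths of length $N_k$ from the origin. This function is
convex in $\tau$. By Jensen's inequality and translation invariance, it is
superadditive in $k$, so $Y(\tau)=\lim Y_k(\tau)/k$ exists. We have $Y(0)=f\,\E n_1$
and $0\leq Y(p)-Y(0)\leq p$. We first show that
\begin{equation}\label{eta}
\eta(p):=\frac{Y(p)-Y(0)}{p}\to0\qquad\mbox{as }p\to0.
\end{equation}

There are arbitrarily large $k$ with $Y_k(p)-Y_{k-1}(p)\leq Y(p)+1$. By convexity,
we can take such a $k$ for which also $\eta(p)\leq p+Y_k'(p)/k$. The derivative
$Y_k'(p)$ is the sum over $j\leq k$ of the expected Gibbs averages of $\Theta_j$ in
the perturbed model.

Fix $j$ and remove the term $p\Theta_j$ from the exponent. This changes the Gibbs
weights by a factor of at most $e^p<2$. Given $n_j=n$, the path in the window $W_j$
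is now distributed as in a system $(n,u,w)$. Here $u$ and $w$ are the perturbed
partition functions of the earlier and the later windows, and their joint law does
not depend on $n$. For this system, $B(0)=Y_{k-1}(p)$ and $\E B(n_j)\leq Y_k(p)$.
Thus $h(n)=B(n)-B(0)-nf$ satisfies $\E h(n_j)\leq2$. Also, $h(n)\geq-D_n$ for even
$n$, by Lemma \ref{LemASS} for the system of length zero. The geometric law is
memoryless, so $\E h(n_j+m)=\E(h(n_j)\mid n_j\geq m)$ for even $m$. Hence the average
of $\Delta_m$ over $n_j$ is
\[
\E h(n_j+m)-\E h(n_j)\leq\frac{\Prob(n_j<m)}{\Prob(n_j\geq m)}\bigl(2+Lm^{2/3}\bigr).
\]
For fixed $m$, this bound tends to zero as $p\to0$, uniformly in $j$ and $k$. Also,
$\Prob(n_j<M)\to0$ for fixed $M$. By Lemma \ref{LemAverage}, the average of $Q_1$
over $n_j$ tends to zero, uniformly in $j$ and $k$. This proves (\ref{eta}).

We return to the unperturbed polymer of length $N$, with $p$ fixed. Let
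$k=\lfloor N/\E n_1\rfloor$, and let $J$ be the set of $j\leq k$ with
$N_j\leq N$ and $n_j>0$. Jensen's inequality gives
\[
p\,\E\sum_{j\in J}\la\Theta_j\ra
\leq\E\log\Bigl\la\exp p\sum_{j\in J}\Theta_j\Bigr\ra=Y_k(p)-Y_k(0)+o(N).
\]
For the equality, note that adding one unperturbed step at the end changes an
expected log-partition function by at most $\beta^2/2$, and removing one term
$p\Theta_j$ changes it by at most $p$. By the law of large numbers, the expected
number of such changes that we need is $o(N)$. Thus
$\E\sum_{j\in J}\la\Theta_j\ra\leq k\eta(p)+o(N)$.

Now apply (\ref{vU}) and (\ref{vTheta}), conditionally on $(n_j)$, to the windows
with $j\in J$ and $n_j\leq\ell$. In these windows $U_t(\ell)\leq U_t(n_j)$. At all
other times use $U_t(\ell)\leq1$. By the Cauchy--Schwarz inequality,
\[
Ng(\ell)\leq L\bigl(k\,\E n_1^2\bigr)^{1/2}\bigl(k\eta(p)\bigr)^{1/2}
+k\,\E n_1I(n_1>\ell)+o(N).
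\]
Since $\E n_1^2\leq L(\E n_1)^2$, we get
$\lim_\ell\limsup_Ng(\ell)\leq L\eta(p)^{1/2}$. It remains to let $p\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th1}]
By Proposition \ref{PropAll} and (\ref{Cg}), $\E\|C\|^2=o(N^2)$. With (\ref{varR}),
this proves (\ref{RS}).

Take $W=(0,N]$. Then $\nabla\log Z_N=\beta\rho$, $\nabla\rho=\beta C$ and
$|\rho|^2=N\la R_{1,2}\ra$. Consider
\[
X=\omega\cdot\rho-\operatorname{div}\rho
=\la H_N\ra-\beta N\bigl(1-\la R_{1,2}\ra\bigr).
\]
Integrating by parts twice gives $\E X^2=\E|\rho|^2+\beta^2\E\|C\|^2=o(N^2)$. By the
convexity of $\log Z_N$ in $\beta$, the distance from $\la H_N\ra/N$ to
$[f'(\beta-),f'(\beta+)]$ tends to zero in probability. If $f$ is differentiable at
$\beta$, it follows that $\la R_{1,2}\ra\to1-f'(\beta)/\beta$ in probability, and by
(\ref{RS}) the same holds for $R_{1,2}$. In all cases,
$\Prob(\la R_{1,2}\ra<q/2)\to0$, where $q>0$ was defined in (\ref{q}).

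Finally, let $\phi$ be smooth and nondecreasing, with $0\leq\phi\leq2$, bounded
derivative, and $\phi'\geq1$ on $[0,1]$. One more integration by parts gives, for
every $x$,
\[
\beta N\,\E\bigl[\phi'(\log Z_N-x)\la R_{1,2}\ra\bigr]
=\E\bigl[\phi(\log Z_N-x)X\bigr]\leq2(\E X^2)^{1/2}.
\]
Therefore
\[
\sup_x\Prob(x\leq\log Z_N\leq x+1)
\leq\Prob\bigl(\la R_{1,2}\ra<q/2\bigr)+\frac{4(\E X^2)^{1/2}}{\beta qN}\to0,
\]
which is (\ref{fluct}). The divergence of the variance follows by Chebyshev's
inequality.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ASS} Aizenman, M., Sims, R. and Starr, S. L. (2003). An extended variational
principle for the SK spin-glass model. \textit{Phys. Rev. B} \textbf{68} 214403.

\bibitem{BRV} Barral, J., Rhodes, R. and Vargas, V. (2012). Limiting laws of
supercritical branching random walks. \textit{C. R. Math. Acad. Sci. Paris}
\textbf{350} 535--538.

\bibitem{Bates} Bates, E. (2021). Full-path localization of directed polymers.
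\textit{Electron. J. Probab.} \textbf{26}.

\bibitem{BC1} Bates, E. and Chatterjee, S. (2020). The endpoint distribution of
directed polymers. \textit{Ann. Probab.} \textbf{48} 817--871.

\bibitem{BC2} Bates, E. and Chatterjee, S. (2020). Localization in Gaussian
disordered systems at low temperature. \textit{Ann. Probab.} \textbf{48} 2755--2806.

\bibitem{BC3} Bates, E. and Chatterjee, S. (2020). Fluctuation lower bounds in planar
random growth models. \textit{Ann. Inst. Henri Poincar\'e Probab. Stat.} \textbf{56}
2406--2427.

\bibitem{BD} Bou\'e, M. and Dupuis, P. (1998). A variational representation for
certain functionals of Brownian motion. \textit{Ann. Probab.} \textbf{26} 1641--1659.

\bibitem{CH} Carmona, P. and Hu, Y. (2002). On the partition function of a directed
polymer in a Gaussian random environment. \textit{Probab. Theory Related Fields}
\textbf{124} 431--457.

\bibitem{Chat} Chatterjee, S. (2015). Absence of replica symmetry breaking in the
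random field Ising model. \textit{Comm. Math. Phys.} \textbf{337} 93--102.

\bibitem{Chen} Chen, W.-K. (2023). A Gaussian convexity for logarithmic moment
generating functions with applications in spin glasses. arXiv:2311.08351.

\bibitem{Comets} Comets, F. (2017). \textit{Directed Polymers in Random
Environments}. Lecture Notes in Math. \textbf{2175}. Springer, Cham.

\bibitem{CN} Comets, F. and Nguyen, V.-L. (2016). Localization in log-gamma polymers
with boundaries. \textit{Probab. Theory Related Fields} \textbf{166} 429--461.

\bibitem{CSY} Comets, F., Shiga, T. and Yoshida, N. (2003). Directed polymers in a
random environment: path localization and strong disorder. \textit{Bernoulli}
\textbf{9} 705--723.

\bibitem{DZ} Das, S. and Zhu, W. (2022). Localization of the continuum directed
random polymer. arXiv:2203.03607.

\bibitem{DS} Derrida, B. and Spohn, H. (1988). Polymers on disordered trees, spin
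glasses, and traveling waves. \textit{J. Stat. Phys.} \textbf{51} 817--840.

\bibitem{FH} Fisher, D. S. and Huse, D. A. (1991). Directed paths in a random
potential. \textit{Phys. Rev. B} \textbf{43} 10728--10742.

\bibitem{GG} Ghirlanda, S. and Guerra, F. (1998). General properties of overlap
probability distributions in disordered spin systems. Towards Parisi ultrametricity.
\textit{J. Phys. A} \textbf{31} 9149--9155.

\bibitem{Kesten} Kesten, H. (1963). On the number of self-avoiding walks.
\textit{J. Math. Phys.} \textbf{4} 960--969.

\bibitem{LK} L\"assig, M. and Kinzelbach, H. (1997). Upper critical dimension of the
Kardar--Parisi--Zhang equation. \textit{Phys. Rev. Lett.} \textbf{78} 903--906.

\bibitem{Pan} Panchenko, D. (2014). The Parisi formula for mixed $p$-spin models.
\textit{Ann. Probab.} \textbf{42} 946--958.

\bibitem{Piza} Piza, M. S. T. (1997). Directed polymers in a random environment: some
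results on fluctuations. \textit{J. Stat. Phys.} \textbf{89} 581--603.

\bibitem{RA} Ruzmaikina, A. and Aizenman, M. (2005). Characterization of invariant
measures at the leading edge for competing particle systems. \textit{Ann. Probab.}
\textbf{33} 82--113.

\end{thebibliography}
\end{document}
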